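\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fw}{\mathfrak w}
\newcommand{\bp}{\mathbf p}

\title{Boundary universality of the open KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider ASEP on an interval whose ends are driven by arbitrary Markov dynamics with positive rates, each acting on finitely many sites. These reservoirs need not be reversible, monotone, or close to solvable ones. We first prove that symmetric exclusion on the half line with any such reservoir has a unique invariant measure, which it approaches at the optimal rate $t^{-1/2}$. Every reservoir therefore has a single effective density. When both effective densities equal $1/2$, we prove that under weakly asymmetric scaling the height function converges to the KPZ equation with Neumann boundary conditions, and that the steady state converges to the stationary measure of that equation.
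\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A reservoir of the open asymmetric simple exclusion process (ASEP) fills and empties one site at constant rates. It stands in for a general contact with the outside world, in the belief that on large scales any local mechanism acts only through one number, its effective density. Corwin and Shen \cite{CS} showed that, near the triple point of the phase diagram, weakly asymmetric open ASEP converges to the Kardar--Parisi--Zhang (KPZ) equation with Neumann boundary conditions. They asked whether this limit is universal, and pointed to the lack of product invariant measures as an obstacle.

In this paper we prove universality with respect to the boundary. The bulk is ASEP, and a reservoir is \emph{any} Markov chain with positive transition rates on the configurations of the last $r$ sites. The rates are fixed to leading order as the system grows, and their ratios may be as large as one likes. We show that each such reservoir has an effective density (Theorem~\ref{thm:H}). If both effective densities are $1/2$, we obtain the open KPZ equation (Theorem~\ref{thm:B}) and its stationary measure (Theorem~\ref{thm:S}).

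Even the first statement is not evident. Consider a reservoir which resets three sites to their majority value, making rare errors. Next to a nearly full bulk it keeps the bulk nearly full, and next to a nearly empty bulk it keeps it nearly empty. The bulk is an unbounded memory: a value written into it is read back after a delay of infinite mean. So one might expect two stationary densities. We show that this never happens.

The proof has three main steps. First, we show that changing the initial density at distances of order $\ell$ has bounded cost, in the sense of relative entropy, for what the reservoir sees up to time $\ell^2$. The change produces a flux of order $1/\ell$, and this can be hidden in the noise of the reservoir. Second, we deduce that a droplet of one stationary phase inside another would survive too long for the second phase to be stationary. Third, a Liouville theorem upgrades uniqueness to a contraction in Hamming distance. The contraction yields correctors with which the G\"artner transform closes at the boundary.

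\subsection{Existing open KPZ results}
The derivation in \cite{CS} builds on G\"artner \cite{Ga} and Bertini--Giacomin \cite{BG}. Parekh \cite{Pa1} extended it to all real boundary parameters. Both papers use one-site reservoirs satisfying Liggett's condition. Gon\c calves, Perkowski and Simon \cite{GPS} treated a case with a product invariant measure. K.~Yang treated non-simple variations of open ASEP \cite{Y1} and a class of SPDEs on the half line \cite{Y3}.

The closest earlier result is Yang's paper \cite{Y2}. It proves convergence of the dynamics and of the steady state when the end sites flip at rate $\frac14+N^{-1/2}a(\eta)$, for an arbitrary local function $a$. There the dynamics is, to leading order, reversible for a Bernoulli measure, and the limiting parameters are Bernoulli expectations. In our setting the reservoir is far from equilibrium at leading order, and no reference measure is available.

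The stationary measure of the open KPZ equation was constructed by Corwin and Knizel \cite{CK} and described in \cite{BKWW,BLD}. It is unique \cite{KM,Pa2}. Its description for all parameters is due to Dunlap, Gu and Rosati \cite{DGR}; see also \cite{SY}.

\subsection{Existing results on general reservoirs}
Erignoux, Landim and Xu \cite{ELX} and Erignoux \cite{Er} studied symmetric exclusion with non-reversible reservoirs. Their assumptions are that the correlation equations close, or that the dependence on the configuration is weak, or that the reservoir is speeded up. General reservoirs which are slowed down with the system size lead to nonlinear boundary conditions, and these can have several stationary solutions \cite{LMS}. To our knowledge, uniqueness for general fixed rates was not known.

We borrow several ideas. Absorbing a difference of initial conditions into the noise is familiar from the ergodic theory of SPDEs \cite{EMS}. Block couplings with restarts are used for chains with infinite memory \cite{JOP,BCJO}, for which uniqueness can fail \cite{BK}. The criteria in \cite{JOP,BCJO} need the cost per dyadic scale to be small, whereas here it can be arbitrarily large. The use of a Liouville theorem to obtain uniform estimates is in the spirit of \cite{AL}.

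\subsection*{Outline}
Section~\ref{sec:def} defines the models and states the results. Section~\ref{sec:hide} compares two initial conditions. Section~\ref{sec:erg} proves uniqueness of the invariant measure. Section~\ref{sec:con} proves the contraction, completes the proof of Theorem~\ref{thm:H}, and constructs the corrector. Section~\ref{sec:main} proves Theorems~\ref{thm:B} and~\ref{thm:S}.

\section{Definitions of the models and the main results}\label{sec:def}

\begin{definition}[Reservoir]
A \emph{reservoir} of range $r\ge1$ is a family of rates $\kappa(\sigma,\sigma')>0$, indexed by distinct $\sigma,\sigma'\in\{0,1\}^r$. It acts on a configuration $\eta$ by replacing $\sigma=(\eta(1),\dots,\eta(r))$ with $\sigma'$ at rate $\kappa(\sigma,\sigma')$. We write $W=\{1,\dots,r\}$.
\end{definition}

\begin{definition}[Half line process]
In the \emph{half line process} on $\{0,1\}^{\mathbb N}$, the values at $b$ and $b+1$ are exchanged at rate $\frac12$ for each bond $b\ge1$, and a reservoir $\kappa$ acts on $W$. We write $L$ for its generator and $P_t$ for its semigroup.
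\end{definition}

\begin{theorem}\label{thm:H}
For every reservoir $\kappa$, the half line process has a unique invariant probability measure $\mu$. For every local function $g$ there is $C<\infty$ such that
\[
\sup_\eta|P_tg(\eta)-\mu(g)|\le C(1+t)^{-1/2}\qquad(t\ge0).
\]
\end{theorem}

The exponent is already sharp for $r=1$. We call $\varrho(\kappa)=\mu(\eta(r))$ the \emph{effective density}. It equals $\mu(\eta(x))$ for all $x\ge r$, since this sequence is bounded and harmonic.

\begin{definition}[Weakly asymmetric ASEP with reservoirs]\label{def:asep}
Let $\eps=N^{-1/2}$. Particles on $\{1,\dots,N\}$ jump right at rate $\frac12e^{\eps}$ and left at rate $\frac12e^{-\eps}$, subject to exclusion. Fix $r'\ge r$. The first $r'$ sites are also updated with nonnegative rates
\[
\kappa^{-}+\eps\dot\kappa^{-}+o(\eps).
\]
Here $\kappa^-$ is a reservoir acting on the first $r$ sites, and $\dot\kappa^-$ is any real array indexed by pairs in $\{0,1\}^{r'}$. The vector $(1-\eta(N),\dots,1-\eta(N-r'+1))$ is updated in the same way, with data $\kappa^+,\dot\kappa^+$.
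\end{definition}

\begin{definition}[Height function and G\"artner transform]
The height $h_t(x)$, $0\le x\le N$, satisfies $h_t(x)-h_t(x-1)=2\eta_t(x)-1$. The value $h_t(r')$ decreases (increases) by $2$ when a particle crosses the bond $(r',r'+1)$ to the right (left). Set
\[
Z_t(x)=\exp\big(\eps h_t(x)+(\cosh\eps-1)t\big),\qquad \cZ^N_T(X)=Z_{N^2T}(NX),
\]
with linear interpolation in $X\in[0,1]$.
\end{definition}

The open KPZ equation with parameters $A,B\in\mathbb R$ is defined as $\log\mathscr Z$, where $\mathscr Z$ is the mild solution of the stochastic heat equation
\begin{equation}\label{e:SHE}
\partial_T\mathscr Z=\tfrac12\partial_X^2\mathscr Z+\mathscr Z\xi,\qquad
\partial_X\mathscr Z(0)=A\mathscr Z(0),\quad\partial_X\mathscr Z(1)=-B\mathscr Z(1),
\end{equation}
and $\xi$ is space-time white noise. We use the following known facts.

\begin{proposition}\label{prop:known}
{\rm(i) (\cite[Propositions 2.7 and 5.9]{CS}, and \cite{Pa1} for general $A,B$.)} For continuous initial data, \eqref{e:SHE} has a unique mild solution. It is strictly positive at positive times if the data are nonnegative and nonzero. Its law is characterized as follows: for each smooth $\psi$ satisfying the boundary conditions, $\int\psi\mathscr Z_T-\frac12\int_0^T\!\int\psi''\mathscr Z_S$ is a continuous local martingale with bracket $\int_0^T\!\int\psi^2\mathscr Z_S^2$.

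{\rm(ii) (\cite{KM,Pa2}.)} The process $\log\mathscr Z_T-\log\mathscr Z_T(0)$ has a unique stationary law $\Pi_{A,B}$.
\end{proposition}

\begin{theorem}\label{thm:B}
Suppose that $\varrho(\kappa^-)=\varrho(\kappa^+)=\frac12$. There are real numbers $A=\mathsf A(\kappa^-,\dot\kappa^-)$ and $B=\mathsf A(\kappa^+,\dot\kappa^+)$, given by \eqref{e:A}, with the following property. If $\cZ^N_0\Rightarrow\mathscr Z_0$ in $C([0,1])$, then $\cZ^N\Rightarrow\mathscr Z$ in $D([0,\bar T],C([0,1]))$ for every $\bar T$, where $\mathscr Z$ solves \eqref{e:SHE} with initial data $\mathscr Z_0$.
\end{theorem}

\begin{theorem}\label{thm:S}
Under the same assumption, let $\eta$ have the unique invariant law of the chain in Definition~\ref{def:asep}. Then the law of $X\mapsto\eps(h(NX)-h(0))$ converges weakly in $C([0,1])$ to $\Pi_{A,B}$.
\end{theorem}

\begin{remark}
The assumption $\varrho=\frac12$ is the tuning to the triple point. It is one scalar condition at each end. By uniqueness it holds for every particle--hole symmetric reservoir, such as the noisy majority rule. The case $r=1$ contains the interval models of \cite{CS,Pa1,Y2}. Our proofs use the positivity of all rates of $\kappa$; we do not treat reservoirs that are merely irreducible.
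\end{remark}

\section{Comparison of initial conditions}\label{sec:hide}

Sections~\ref{sec:hide}--\ref{sec:con} concern the half line process. Constants may depend on $\kappa$, and $\|\cdot\|$ is the supremum norm. An event depending on a large parameter has \emph{overwhelming probability} if its complement has probability smaller than every negative power of the parameter.

\subsection{Labels}
Fix $\Gamma>\max_\sigma\sum_{\sigma'}\kappa(\sigma,\sigma')$. The reservoir can be realized by a clock which \emph{rings} at rate $\Gamma$ and then applies a stochastic matrix $K$ with positive entries. Let $\mathsf N$ be the kernel on $\{0,1\}^r$ which replaces each coordinate, independently with probability $\gamma$, by a fair bit. Fix $\gamma>0$ so small that $K'=\mathsf N^{-1}K\mathsf N^{-1}$ has positive entries. Then $K'$ is stochastic and
\[
K=\mathsf NK'\mathsf N.
\]

Each site carries a \emph{label} with a value in $\{0,1\}$, and each bond exchanges its two labels at rate $\frac12$. We call these exchanges the \emph{stirring}. At a ring, the $r$ labels in $W$ are destroyed. Their values pass through $\mathsf N$ (the \emph{read noise}) to give $r$ \emph{readings}. The readings pass through $K'$ and then $\mathsf N$ (the \emph{write noise}) to give the values of $r$ \emph{new} labels. Labels present at time $0$ are \emph{old}. Let $\mathcal O_t$ be the set of their positions at time $t$. Let $\hat\eta_t$ be obtained from $\eta_t$ by putting independent fair bits on $\mathcal O_t$.

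A label performs a simple random walk on $\mathbb N$, killed at rate $\Gamma$ in $W$. Let $p_t$ be its symmetric transition kernel and let $\varphi_t=p_t1$. Put $Df(x)=\max_{|y-x|=1}|f(y)-f(x)|+|f(x)|\one_W(x)$. The reflection coupling, the local limit theorem and optional stopping give the standard bounds
\begin{equation}\label{e:walk}
\|Dp_tw\|\le \frac{C\|w\|}{\sqrt{1+t}},\qquad p_t(x,y)\le\frac C{\sqrt{1+t}},\qquad\sum_yy\,p_t(x,y)\le Cx.
\end{equation}
With the semigroup property these imply
\begin{equation}\label{e:walk2}
\varphi_t(x)\le Cxt^{-1/2},\qquad p_t(x,y)\le Cxt^{-1},\qquad|p_t(x,y+1)-p_t(x,y)|\le Cxt^{-3/2}.
\end{equation}

For deterministic $\eta_0$, let $e_t$ be either of the centered fields
\[
\one_{\mathcal O_t}-\varphi_t\qquad\text{or}\qquad\eta_t-\hat\eta_t-p_t(\eta_0-\tfrac12).
\]
Then, for every $a\in\ell^2$,
\begin{equation}\label{e:var}
\E\Big(\sum_xa(x)e_t(x)\Big)^2\le C\sum_xa(x)^2\varphi_t(x).
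\end{equation}
Indeed, $p_{t-s}a(X_s)$ is a martingale for each old label $X$, and at most $r\vee2$ of these jump at once. So the bracket of a sum of them with bounded weights is at most $C$ times the sum of their brackets. The fair bits contribute $\frac14\sum a^2\varphi_t$.

\subsection{Two replicas}
\emph{Mark} each label, old or new, independently with probability $\gamma$. Let $\cE$ be the $\sigma$-field generated by the ring times, the marked sites at all times, and all exchanges that involve an unmarked label. Given $\cE$, the exchanges between two marked labels are still Poisson processes.

Condition on the label at $z\in W$ at time $0$ being marked. Let $k^z_t(x)$ be the probability, given $\cE$, that it is alive and at $x$ at time $t$. Define
\[
q_t(w)=\sum_{z\in W}\E\Big(\sum_xk_t^z(x)w(x)\Big)^2,\qquad [w]_T^2=\int_0^Tq_t(w)\,dt\quad(T\le\infty).
\]
Then $[\,\cdot\,]_T$ is a seminorm, and $|w|\le w'$ implies $[w]_T\le[w']_T$.

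\begin{lemma}\label{lem:rep}
Let $\|w\|\le1$.
\begin{enumerate}
\item[(i)] $q_t(p_sw)\le C/(1+t+s)$ for all $s,t\ge0$.
\item[(ii)] For every $\delta>0$ there is $\theta>0$ with the following property. If $s\ge1$ and $|\sum_{x\le y}w(x)|\le\theta y$ for all $y\le\sqrt s/\theta$, then $[p_sw]_s\le\delta$.
\item[(iii)] $\E[p_se_u]_\infty^2\le C(s+u)^{-1/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X,X'$ be two copies of the path of the label, independent given $\cE$. We call them replicas. In their joint filtration with the marks, each is a killed random walk. They jump together only when they are on the same site, or when one ring kills both. It\^o's formula for the product of the martingales $p_{t-u}w(X_u)$ and $p_{t-u}w(X'_u)$, with Cauchy--Schwarz on $W$, gives
\begin{equation}\label{e:prod}
q_t(w)\le\sum_{z\in W}\Big(p_tw(z)^2+C\int_0^t\E\sum_xk_u^z(x)^2\,\big(Dp_{t-u}w(x)\big)^2du\Big).
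\end{equation}
Let $\chi(t)=\sum_z\E\sum_xk_t^z(x)^2$, which is the sum over $z$ of $\PP(X_t=X_t',\text{ alive})$. We claim that
\begin{equation}\label{e:chi}
\chi(t)\le C(1+t)^{-5/4}.
\end{equation}

The function $\chi$ is nonincreasing, because $k_t^z$ evolves by doubly substochastic maps. Suppose both replicas are alive at a time $t\geq 1$, and consider $\sqrt t\,(1-e^{-|X-X'|/\sqrt t})$ until one is killed. It lies in $[0,\sqrt t]$ and increases by at least $\frac12$ whenever the replicas separate. Off the diagonal its drift is at least $-Ct^{-1/2}$, except when a replica is at site $1$, and the total time spent there has bounded mean. Hence the expected number of separations during $[t,2t]$ is at most $C\sqrt t$.

With overwhelming probability, in every subinterval of $[t,2t]$ of length $t^{1/4}$ through which it lives, $X$ has range at least $t^{1/12}$. A label that moves a distance $n$ has been exchanged with at least $n$ distinct labels. Marks are independent of the stirring, so with overwhelming probability one of these labels is marked. Such an exchange moves $X$ alone. Thus every stay on the diagonal lasts at most $t^{1/4}$, and
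\[
\chi(2t)\le\frac1t\int_t^{2t}\chi\le Ct^{-1/4}q_t(1)+Ct^{-2}.
\]
On the other hand, \eqref{e:prod} and \eqref{e:walk} give
\[
q_t(1)\le\frac C{1+t}+C\int_0^t\frac{\chi(u)}{1+t-u}\,du.
\]
So a bound $\chi(t)\le Ct^{-\beta}$ with $\beta<1$ improves to any exponent below $\beta+\frac14$. After finitely many steps $\beta>1$. Then $q_t(1)\le C/t$, and \eqref{e:chi} follows.

Part (i) follows from \eqref{e:prod}, \eqref{e:walk} and \eqref{e:chi}. For (ii), let $\tau\in[s,2s]$ and $M=\theta^{-1/3}$. Sum by parts on $[1,M\sqrt s]$ using \eqref{e:walk2}, and bound the rest by the last estimate in \eqref{e:walk}. This gives
\[
|p_\tau w(x)|\le Cxs^{-1/2}(\theta M^2+M^{-1})\le C\theta^{1/3}xs^{-1/2}.
\]
Apply \eqref{e:prod} to $p_sw$, using this bound for $u\le u_0$ and \eqref{e:walk} for $u>u_0$. For $t\le s$ we get $s\,q_t(p_sw)\le C(u_0)\theta^{2/3}+Cu_0^{-1/4}$, which proves (ii).

For (iii), note that $p_sk^z_t$ is a conditional expectation of $k^z_{t+s}$. By \eqref{e:var} and Jensen's inequality,
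\[
\E[p_se_u]^2_\infty\le C\sum_z\int_s^\infty\E\sum_xk^z_t(x)^2\varphi_u(x)\,dt\le C\int_s^\infty\min(t^{-5/4},u^{-1/2})\,dt.
\]
The second entry of the minimum comes from $\E\sum_x k_t^z(x)\varphi_u(x)=\varphi_{t+u}(z)$.
\end{proof}

\subsection{Hiding the old labels in the noise}
The \emph{record} on $[0,T]$ consists of the ring times, the readings, and $\hat\eta_T$. Let $Q_\eta$ be its law when $\eta_0=\eta$. Define
\[
d_T(\eta,\eta')=\big[\,|\eta-\eta'|\,\big]_T,\qquad\cW_T(\nu,\nu')=\inf\E\big(1\wedge d_T(\eta,\eta')\big),
\]
where the infimum is over couplings of $\nu$ and $\nu'$. For $0<T<\infty$, $d_T$ is a metric for the product topology, and $\cW_T$ metrizes weak convergence. Both increase with $T$.

\begin{proposition}\label{prop:hide}
{\rm(a)} $\|Q_\eta-Q_{\eta'}\|_{\rm TV}\le C[\eta-\eta']_T$.

{\rm(b)} For all $M,\delta>0$ there is $\delta'>0$, independent of $T$, such that $d_T(\eta,\eta')\le M$ and $Q_\eta(E)\le\delta'$ imply $Q_{\eta'}(E)\le\delta$.
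\end{proposition}

\begin{proof}
Extend the notation $Q_\pi$ to product Bernoulli initial laws with means $\pi\in[0,1]^{\mathbb N}$. Let $w=\eta'-\eta$, and let $\pi$ and $\pi+\beta w$ lie on the segment from $\eta$ to $\eta'$, with $0<\beta\le\gamma/2$.

Mark a new label if its value comes from the write noise. Mark an old label if its reading is to come from the read noise. These marks are independent with probability $\gamma$. Index the readings of marked labels by $i$, and code them as signs $y_i$. The record is a function of $\cE$, of $y$, and of auxiliary variables independent of $y$ and of the stirring. To see this, note that the paths of unmarked labels are $\cE$-measurable, and that $\hat\eta_T$ has independent fair bits on the marked sites. Under $\pi$, the signs $y_i$ are independent and fair given $\cE$.

The record depends on the value of the old label from $x$ only through its single reading, which has mean $(1-\gamma)\pi(x)+\gamma/2$. So we obtain $Q_{\pi+\beta w}$ by changing one thing: the sign read from a marked old label from $x$ now has mean $\beta'w(x)$, where $\beta'=2\beta(1-\gamma)/\gamma\le1$. Let $w_i=w(x)$ if reading $i$ comes from the old label from $x$, and $w_i=0$ if it comes from a new label. Given $\cE$, the new law of $y$ has density
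\[
\mathcal D(y)=\sum_S\beta'^{|S|}\,\E\Big(\prod_{i\in S}w_i\Bigm|\cE\Big)\prod_{i\in S}y_i.
\]
The system of stirring, rings and marks is invariant under time reversal. Tracing labels backward from the rings therefore gives
\begin{equation}\label{e:rev}
\E\sum_i\E(w_i\mid\cE)^2=\gamma\Gamma\,[w]_T^2,
\end{equation}
and likewise for $|w|$. So the derivative of $\mathcal D$ at $\beta=0$ has $L^1$ norm at most $C[w]_T$. Integrating along the segment proves (a).

For (b) we use negative dependence \cite{BBL}. If particles start from a deterministic set and are moved by deterministic permutations and independent random transpositions, then the probability that all sites of a set are occupied is at most the product of the one-site probabilities. Apply this, given $\cE$, to the marked old labels with $|w|=1$, treating a reading as a move to a fresh site. It gives
\[
\E(\mathcal D^2\mid\cE)\le\prod_i\big(1+\E(|w_i|\mid\cE)^2\big).
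\]
By Jensen's inequality and \eqref{e:rev}, the relative entropy of $Q_{\pi+\beta w}$ with respect to $Q_\pi$ is at most $\E\log\E(\mathcal D^2\mid\cE)\le\gamma\Gamma M^2$. Hence $Q_{\pi+\beta w}(E)\le(1+\gamma\Gamma M^2)/\log(1/Q_\pi(E))$. We pass from $\eta$ to $\eta'$ in $\lceil2/\gamma\rceil$ such steps.
\end{proof}

We note three consequences. Lemma~\ref{lem:rep}(i) gives, for $M\ge1$,
\begin{equation}\label{e:log}
d_{MT}^2\le d_T^2+C\log M.
\end{equation}
Since $|\eta_T-\hat\eta_T|\le\one_{\mathcal O_T}$, parts (i) and (iii) give
\begin{equation}\label{e:hat}
d_{T'}(\eta_T,\hat\eta_T)\le C\sqrt{T'/T}+[\one_{\mathcal O_T}-\varphi_T]_\infty,\qquad\E[\one_{\mathcal O_T}-\varphi_T]_\infty\le CT^{-1/20}.
\end{equation}
Coupling the records maximally then gives
\begin{equation}\label{e:step}
\cW_{T'}(\delta_\eta P_T,\delta_{\eta'}P_T)\le C\big(d_T(\eta,\eta')+\sqrt{T'/T}+T^{-1/20}\big).
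\end{equation}

\section{Uniqueness of the invariant measure}\label{sec:erg}

\subsection{The density profile}
For $\varrho\in[0,1]$ put
\[
\Sigma_y(\eta)=\sum_{x\le y}(\eta(x)-\varrho),\qquad I(s,t)=\int_s^t(\eta_u(r)-\varrho)\,du,
\]
and let $\cG(\theta,n,Y)$ be the set of $\eta$ with $|\Sigma_y(\eta)|\le\theta y+n$ for all $y\le Y$.

The record determines $I$ up to a small error. Let $S_t$ be the sum, over the rings in $[0,t]$, of $\Gamma^{-1}\big((\sigma_r-\gamma/2)/(1-\gamma)-\varrho\big)$, where $\sigma_r$ is the reading at site $r$. Then $S_t-I(0,t)$ is a martingale with bracket at most $Ct$.

In turn, $I$ determines the profile. Let $f_s$ solve $\partial_sf=\frac12\Delta f$ on $(r,\infty)$, with $f_s(r)=0$ and $f_0=\one_{(r,y]}$. Put $\ell_y(s)=\frac12f_s(r+1)$. Dynkin's formula for $\sum_{x>r}f_{t-u}(x)(\eta_u(x)-\varrho)$ gives
\begin{equation}\label{e:prof}
\Sigma_y(\eta_t)=\sum_{x>r}f_t(x)(\eta_0(x)-\varrho)+\int_0^t\ell_y(s)(\eta_{t-s}(r)-\varrho)\,ds+M_{y,t}+O(1).
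\end{equation}
The martingale term satisfies $\E M_{y,t}^2\le C\sum_x f_0(x)^2\le Cy$. By the reflection principle,
\begin{equation}\label{e:prof2}
\sum_xf_t(x)\le Cy^2t^{-1/2},\qquad|\ell_y'(s)|\le C(1+s)^{-3/2}\min(1,y^2/s).
\end{equation}
The integral in \eqref{e:prof} equals $-\int_0^\infty\ell'_y(s)\,I((t-s)_+,t)\,ds$. So it is at most $C(\theta y+n)$ in absolute value if $|I(t-s,t)|\le\theta s+n$ for all $s\le t$. The terms $M_{y,t}$ are controlled, for $y$ a perfect square, by Chebyshev's inequality and a union bound. Other $y$ follow because $|\Sigma_{y+1}-\Sigma_y|\le1$.

In particular, let $\mu$ be an ergodic invariant measure and $\varrho=\mu(\eta(r))$. Letting $t\to\infty$ and using Birkhoff's theorem, we get
\begin{equation}\label{e:good}
\lim_{n\to\infty}\mu\big(\cG(\theta,n,\infty)\big)=1\qquad\text{for every }\theta>0.
\end{equation}

\subsection{Coupling two systems with the same density}

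\begin{proposition}\label{prop:restart}
For every $\delta>0$ there is $\theta>0$ such that the following holds for every $n$ and all $T\ge T(\delta,n)$. Suppose that two initial laws $\nu,\nu'$ both satisfy, with the same $\varrho$,
\begin{equation}\label{e:hyp}
\frac1T\int_0^T\PP\big(\eta_t\notin\cG(\theta,n,\sqrt T/\theta)\big)\,dt\le\theta.
\end{equation}
Then $\cW_{\theta T}(\nu P_T,\nu'P_T)\le\delta$.
\end{proposition}

\begin{proof}
We choose constants $\delta_1,\ \delta_2\le\frac1{100},\ k_0^{-1},\ \theta_0,\ \theta$ in this order, each small in terms of $\delta$ and the previous ones. Call $w=\eta-\eta'$ \emph{flat} if $|\sum_{x\le y}w(x)|\le\theta_0y$ for all $y\le\sqrt T/\theta_0$. A flat $w$ vanishes on $[1,1/\theta_0)$, since it is integer valued.

\emph{One attempt.} Suppose the difference $w$ is flat at a time $s\le T/2$. Let $J=\lfloor\log_2T\rfloor$, let $t_k=2^{k-J}(T-s)$ for $k_0\le k\le J$, and let $t_{k_0-1}=0$. Block $k$ is the time interval $[s+t_{k-1},s+t_k]$. At the start of a block we declare all labels old. We couple the two records on the block maximally, and complete each to a trajectory using its conditional law. The block succeeds if the records agree. The attempt stops at the end of the first block that fails. Let $\mathsf s_k$ be the probability that all blocks up to $k$ succeed, with $\mathsf s_{k_0-1}=1$. We claim that
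\begin{equation}\label{e:surv}
\mathsf s_{k+1}\ge(1-\delta_2)\mathsf s_k\qquad(k_0-1\le k<J).
\end{equation}

For the first block this follows from Proposition~\ref{prop:hide}(a) when $\theta_0$ is small. After a successful block the two versions of $\hat\eta$ agree. So if all blocks up to $k$ succeed, the difference at time $s+t_k$ is
\[
p_{t_k}w+\sum_{j=k_0}^kp_{t_k-t_j}(e^j-e'^j),
\]
where $e^j,e'^j$ are the fields $e$ of the two copies for block $j$. Proposition~\ref{prop:hide}(a) and Lemma~\ref{lem:rep}(ii),(iii) give
\[
\mathsf s_k-\mathsf s_{k+1}\le\tfrac12\delta_2\,\mathsf s_k+Ck2^{-k/20}.
\]
Since $2^{-1/20}<1-\delta_2$, the claim follows by induction when $k_0$ is large.

\emph{The coupling.} Before time $T/2$, whenever no attempt is running, we run the copies independently until both lie in $\cG(\theta,n,\sqrt T/\theta)$. We then run them for one unit of time with the same stirring, and we start an attempt if the difference has become flat. After time $T/2$ no attempt is started. Each copy has the correct law, because the length of a block is known at its start.

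The difference becomes flat with probability at least $c(n,\theta)>0$. Indeed, fix $R\ge2n/\theta$. It is enough that bond $R$ makes no exchange, that both copies end up empty on $[1,R]$, and that each bond $y>R$ makes at most $\theta y$ exchanges. The partial sums of the difference are then at most $7\theta y$.

Let $k_1$ be the largest integer with $2^{k_1}\le\delta_1T$. Call an attempt \emph{long} if its block $k_1$ succeeds. By \eqref{e:surv}, the expected time an attempt spends in blocks up to $k_1$ is at most
\[
C\sum_{k\le k_1}\mathsf s_{k-1}2^k\le C\delta_1T\,\mathsf s_{k_1}.
\]
Summing over attempts, the expected time spent in attempts before the first long one is at most $C\delta_1T$. Also $\mathsf s_{k_1}\ge T^{-1/2}$, so the unit steps before it take expected time at most $\sqrt T/c(n,\theta)$. The waiting takes expected time at most $2\theta T$ by \eqref{e:hyp}. So for large $T$, a long attempt starts before $T/2$ with probability at least $1-C\delta_1$.

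By \eqref{e:surv}, this attempt then succeeds up to time $T$ with probability at least $1-C\delta_2\log(1/\delta_1)$. Its last block has length at least $T/4$. On success, \eqref{e:hat} shows that it contributes at most $C\sqrt\theta+CT^{-1/20}$ to $\cW_{\theta T}$.
\end{proof}

\subsection{Droplets}

\begin{proposition}\label{prop:uniq}
The half line process has a unique invariant measure.
\end{proposition}

\begin{proof}
Existence follows from compactness. Two ergodic invariant measures with the same density are equal, by \eqref{e:good} and Proposition~\ref{prop:restart}. Suppose that $\mu,\mu'$ are ergodic with densities $\varrho>\varrho'$. Center $I$ and $S$ at $\varrho$, and put $\epsilon_0=(\varrho-\varrho')/8$.

Say that a random configuration $\eta$ is a \emph{$T$-droplet} if it can be coupled with some $\zeta$, of law at most $2\mu$, so that $d_T(\eta,\zeta)\le1$. We claim that there is $M\ge100$ such that, for large $T$, the process started from any $T$-droplet satisfies
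\begin{equation}\label{e:drop}
\PP\Big(\sup_{t\le MT}|I(0,t)|>\epsilon_0T\Big)\le\tfrac14,\qquad\cW_{100T}\big(\mathrm{Law}(\eta_{MT}),\mu\big)\le\tfrac14.
\end{equation}
For fixed $M$, Proposition~\ref{prop:hide}(b) and \eqref{e:log} give a transfer principle for records of duration at most $MT$. If an event has probability $o(1)$ when we start from $\zeta$, as $T\to\infty$, then it has probability $o(1)$ when we start from $\eta$. The first bound in \eqref{e:drop} follows by applying this to $S$, using the ergodic theorem for $\mu$.

For the second, let $\delta$ be small, take $\theta$ from Proposition~\ref{prop:restart}, and write $M=M_1+M_2$ with $M_2\ge100/\min(\theta,\delta^2)$. Let
\[
\mathcal T=\{\zeta:\cW_{100T}(\delta_\zeta P_{M_2T},\mu)\le\delta\}.
\]
By \eqref{e:good} and the ergodic theorem, for suitable $n$ the set of starting points satisfying \eqref{e:hyp} has $\mu$-measure tending to one. Hence $\mu(\mathcal T)\to1$. By \eqref{e:hat}, we can choose $M_1$ so that $d_{M_2T}(\eta_{M_1T},\hat\eta_{M_1T})\le\delta$ with probability $1-o(1)$, from any starting point.

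Thus, with probability $1-o(1)$, $\hat\zeta_{M_1T}$ is within $d_{M_2T}$-distance $\delta$ of $\mathcal T$. By the transfer principle so is $\hat\eta_{M_1T}$, and then $\eta_{M_1T}$ is within $2\delta$ of $\mathcal T$. Now \eqref{e:step} bounds the second quantity in \eqref{e:drop} by $C\delta+o(1)$. This proves the claim.

By \eqref{e:drop} we may couple $\eta_{MT}$ with a sample of $\mu$, independently of the future. We obtain an event of probability at least $\frac12$ on which $\sup_{t\le MT}|I(0,t)|\le\epsilon_0T$, and conditionally on which $\eta_{MT}$ is a $100T$-droplet.

Fix a large $T_0$, and $R$ with $[\one_{(R,\infty)}]_{T_0}\le1$. From any initial condition, each pattern on $[1,R]$ has probability at least $c>0$ at time $1$. So $\eta_1$ is a $T_0$-droplet conditionally on an event of probability $c$. Iterating, there is $t_0$ such that for all $\eta$ and $j$,
\[
\PP_\eta(F_j)\ge c2^{-j},\qquad F_j=\{I(0,t)>-4\epsilon_0t\ \text{ for all }t\in[t_0,100^jT_0]\}.
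\]

Now consider the stationary process with law $\mu'$, indexed by $t\in\mathbb R$. After increasing $t_0$, the event $F=\{I(-t,0)<-4\epsilon_0t\text{ for all }t\ge t_0\}$ has probability at least $\frac12$. By the Markov property $\PP(F\cap F_j)\ge c2^{-j-1}$. But two time shifts of $F\cap F_j$ are disjoint if the shifts differ by an amount in $[t_0,100^jT_0]$. Hence $\PP(F\cap F_j)\le C100^{-j}$, a contradiction for large $j$.
\end{proof}

From now on $\mu$ is the invariant measure and $\varrho=\mu(\eta(r))$.

\begin{proposition}\label{prop:poly}
As $t\to\infty$, $\delta_\eta P_t\to\mu$ weakly, uniformly in $\eta$. Moreover, there is $c_0\in(0,\frac12]$ with the following property. For any coupling of two copies whose deterministic initial conditions differ in at most one site,
\begin{equation}\label{e:poly}
\Big\|\sum_{x\le y}(\eta_t(x)-\eta'_t(x))\Big\|_{L^2}\le Cy^{1-c_0}\qquad(t\ge0,\ y\ge1).
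\end{equation}
\end{proposition}

\begin{proof}
Uniqueness and compactness give $\sup_\eta|\E_\eta I(0,s)|=o(s)$. Azuma's inequality, applied to blocks of large fixed length, then gives $\PP_\eta(|I(t-s,t)|>\theta s)\le C_\theta e^{-c_\theta s}$ for every $\theta>0$. By \eqref{e:prof} and \eqref{e:prof2}, the law $\delta_\eta P_t$ satisfies \eqref{e:hyp} once $n$ and $t/T$ are large. So for every $\delta>0$ there is $M$ such that, for all large $T$,
\begin{equation}\label{e:unif}
\sup_\eta\sup_{t\ge MT}\cW_T(\delta_\eta P_t,\mu)\le\delta.
\end{equation}
This gives the first assertion.

Let $V(T)=\sup_\eta(\E_\eta S_T^2)^{1/2}$. Since $\E_\mu S_T=0$, Proposition~\ref{prop:hide}(a) and \eqref{e:unif} give $|\E_\eta(S_{t+T}-S_t)|\le C\sqrt\delta\,V(T)$ for $t\ge MT$. Expanding the square of a sum of $m$ blocks,
\[
V(mT)^2\le\big((2M+3)m+C\sqrt\delta\,m^2\big)V(T)^2\le\tfrac14m^2V(T)^2
\]
for small $\delta$ and large $m$. As $V$ is subadditive, $V(T)\le C(1+T)^{1-c_0/2}$ for some $c_0\in(0,\frac12]$. The same bound holds for $I$. Insert it in \eqref{e:prof} and use \eqref{e:prof2}. The first terms of \eqref{e:prof} for the two copies differ by at most $1$, and \eqref{e:poly} follows.
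\end{proof}

\section{Contraction and the boundary corrector}\label{sec:con}

Let $\partial_xf$ be the change in $f$ when $\eta(x)$ goes from $0$ to $1$. Let $\nabla_bf$ be the change under the exchange at bond $b$, and let $\Lip(f)=\sup_x\|\partial_xf\|$. Let $\omega$ denote a realization of the stirring on the bonds $b\ge R$, and $P^\omega_{s,t}$ the transition operators given $\omega$. We only consider $\omega$ for which, in each bounded time interval, infinitely many bonds make no exchange. The main result of this section is the following.

\begin{proposition}\label{prop:con}
For all $\delta>0$ and $r_1\ge r$ there are $t_0$ and $R$ such that, for all $\omega$ and all continuous $f$,
\[
\max_{x\le r_1}\|\partial_xP^\omega_{0,t_0}f\|\le\delta\Lip(f).
\]
\end{proposition}

\subsection{Preliminary estimates}
We use three elementary facts.

\smallskip\noindent(F1) Two copies that differ only at $y$, run with the same randomness, differ only in the value of the label from $y$ until that label is read.

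\smallskip\noindent(F2) Two copies that differ by an exchange at a large bond $b$ can be coupled so that the two discrepancies move as labels and annihilate at rate $1$ when adjacent. With probability at least $1-C/b$, they annihilate before either leaves $[b/2,2b]$. To see this, let $d$ be their distance and $m$ the sum of their displacements, and stop at annihilation or when $d\vee|m|\ge b/4$. Both $d$ and $m^2-d^2$ are martingales except when $d=1$, and the time spent there has mean at most $1$. So $\E d\le C$ and $\E m^2\le Cb$ at the stopping time.

\smallskip\noindent(F3) If $\eta=\eta'$ beyond $Y$, and $H(b)=\sum_{x\le b}(\eta(x)-\eta'(x))$, then
\[
|f(\eta)-f(\eta')|\le\sum_{b<Y}|H(b)|\,\|\nabla_bf\|+|H(Y)|\,\|\partial_Yf\|.
\]
Indeed, one height function can be turned into the other by flipping one corner at a time.

\smallskip
We also need a barrier. For $1<\alpha<\alpha'<2$ and $z\ne0$ in the closed positive quadrant, let
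\[
\Psi(z)=|z|^{-\alpha}\cos\big(\alpha'(\arg z-\pi/4)\big).
\]
It is symmetric and comparable to $|z|^{-\alpha}$. It satisfies $\Delta\Psi\le-c|z|^{-\alpha-2}$, and $\partial_1\partial_2\Psi\ge c|z|^{-\alpha-2}$ on the diagonal.

\begin{lemma}\label{lem:one}
Start from any $\eta$. Let $m_i$ be the probability that the label from $y$ is read at the $i$th ring $t_i$, given the ring times and the trajectory $(\eta_t)$. For every $\delta>0$,
\[
\E\sum_{t_i\le y^3}m_i^2\le C_\delta\,y^{-2+\delta}.
\]
\end{lemma}

\begin{proof}
Under this conditioning, the exchanges between labels of equal value remain Poisson. Let $X,X'$ be two conditionally independent replicas of the label, and $z=(X,X')$. The left side is the probability that one ring kills both before time $y^3$. As before, each replica is a killed random walk, and they move together only on the diagonal. Let $\iota>0$ be small, $B=y^\iota$ and $Y=y^{1-4\iota}$.

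We first show that, with overwhelming probability, no stay on the diagonal inside $\{B^2\le|z|\le2Y\}$ before time $y^3$ lasts longer than $B$. Each of the following holds with overwhelming probability.
\begin{itemize}
\item Neither replica enters $[1,2Y]$ before time $y^{2-\iota}$.
\item At each integer time in $[y^{2-\iota},y^3]$, each interval of length $3B$ in $[1,3Y]$ contains at most $B^{1/4}$ old labels. To check this, let each ring kill at only one uniformly chosen site of $W$, which can only increase the number of old labels. They then satisfy the negative dependence used in Proposition~\ref{prop:hide}, and their mean number in such an interval is at most $1$ by \eqref{e:walk2}.
\item During a time interval of length $B/2$ in this region, $X$ is exchanged with at least $B^{1/3}$ distinct labels, all of which started within distance $B$ of it.
\end{itemize}
So most of these labels are new. Independently of the stirring, each new label has received the value of $X$ from the write noise with probability $\gamma/2$. An exchange with such a label moves $X$ alone. This proves the assertion.

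Let $\mathsf a$ be the age of the current stay on the diagonal, with $\mathsf a=0$ off the diagonal. Stop if $\mathsf a$ reaches $B$. Define
\[
\Xi=\Psi(z)-C_1|z|^{-\alpha-2}\big(\mathsf a+2B|X-X'|\big),
\]
and set $\Xi=0$ once a replica is killed. On $\{B^2\le|z|\le2Y\}$, $\Xi$ is comparable to $|z|^{-\alpha}$ before the killing. It is a supermartingale there if $C_1$, and then $y$, are large:
\begin{itemize}
\item Off the diagonal, its drift is at most $-c|z|^{-\alpha-2}+CB|z|^{-\alpha-3}$. The effect of the reflection at site $1$ is dominated by the killing.
\item On the diagonal, common jumps add at most $C|z|^{-\alpha-2}$ to the drift, and the growth of $\mathsf a$ compensates for this.
\item At a separation, the increase of $2B|X-X'|$ compensates for the reset of $\mathsf a$.
\end{itemize}
So after entering $\{|z|\le Y\}$, the pair reaches $\{|z|\le B^2\}$ alive before $\{|z|\ge2Y\}$ with probability at most $C(B^2/Y)^\alpha$. Each return to $\{|z|\ge2Y\}$ requires an upcrossing of $[Y,\sqrt2\,Y]$ by a replica, and the expected number of these is bounded. The total probability is at most $Cy^{-\alpha(1-6\iota)}$. Take $\alpha$ close to $2$ and $\iota$ small.
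\end{proof}

\subsection{A Liouville theorem}

\begin{proof}[Proof of Proposition~\ref{prop:con}]
Let $\mathcal V_n$ be the set of families $v_s=P^\omega_{s,t}f$, $0\le s\le t$, with $t\ge n$, $R\ge n$, and $\Lip(v_s)\le1$ for all $s$. Define the decreasing limits
\[
\Lambda(x)=\lim_{n\to\infty}\sup_{\mathcal V_n}\|\partial_xv_0\|,\qquad\Lambda'(b)=\lim_{n\to\infty}\sup_{\mathcal V_n}\|\nabla_bv_0\|.
\]
We show that $\Lambda\equiv0$. In each estimate below, we first let $n\to\infty$ with all other parameters fixed. The conditioning on $\omega$ then has no effect on the law of any bounded space-time region. Also $\|\partial_xv_s\|$ and $\|\nabla_bv_s\|$ may be replaced by $\Lambda(x)$ and $\Lambda'(b)$, because $v_{s+\cdot}\in\mathcal V_{n-s}$.

\emph{Step 1: decay of $\Lambda$.} Suppose that $\Lambda(x)\le Cx^{-\beta}$ for some $\beta\in[0,1-c_0/2]$. This holds for $\beta=0$. By (F2), $\Lambda'(b)\le Cb^{-1-\beta}$. Let $\iota=c_0/10$, $T=y^{2+2\iota}$ and $Y=y^{1+2\iota}$.

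Let $J_i=v_{t_i}(\eta_{t_i})-Kv_{t_i}(\eta_{t_i-})$ and $\mathcal Q=\E\sum_{t_i\le T}J_i^2$. Since $K$ has positive entries, the squared oscillation of $v_{t_i}$ over the patterns on $W$ is at most $C$ times the conditional variance of $J_i$. By (F1), conditioning on the trajectory, Cauchy--Schwarz and Lemma~\ref{lem:one},
\begin{equation}\label{e:rec}
|\partial_yv_0(\eta)|\le Cy^{-1+\iota}\sqrt{\mathcal Q}+\sum_xp_T(y,x)\Lambda(x)+o(1).
\end{equation}
By \eqref{e:walk2}, the sum is at most $CyT^{-(1+\beta)/2}\le Cy^{-\beta-\iota}$.

We now bound $\mathcal Q$. The sum $\sum J_i$ is orthogonal to the rest of the martingale $v_s(\eta_s)$, so $\mathcal Q=\E\big(v_T(\eta_T)\sum J_i\big)$. It also has mean zero given the stirring and the ring times. Hence $\sqrt{\mathcal Q}\le\|v_T(\eta_T)-v_T(\eta'_T)\|_{L^2}$, where $\eta'$ is a copy that is independent given the stirring and the ring times. The two copies differ only on new labels. There are at most $r$ of these per ring, and with overwhelming probability they all lie in $[1,Y]$. By (F3) and \eqref{e:poly}, in the limit,
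\[
\sqrt{\mathcal Q}\le C+C\sum_{b\le Y}b^{-\beta-c_0}\le CY^{1-\beta-c_0/2}.
\]
So \eqref{e:rec} gives $\Lambda(y)\le Cy^{-\beta-\iota}$. After finitely many steps,
\begin{equation}\label{e:dec}
\Lambda(y)\le Cy^{-1+c_0/2},\qquad\Lambda'(b)\le Cb^{-2+c_0/2}.
\end{equation}

\emph{Step 2: $\Lambda\equiv0$.} Let $\eta,\eta'$ differ only at $x$. Fix $s$ and $Y_0<Y$, with $Y>x$. Give the two copies the same stirring on the bonds $b\ge Y$. If some bond in $[Y,2Y)$ makes no exchange before time $s$, couple them, conditionally on that stirring, so that they agree on $[1,Y_0]$ at time $s$ with maximal probability. They then agree beyond $2Y$. Otherwise use the same randomness everywhere. This second case contributes $o(1)$ to $\E|v_s(\eta_s)-v_s(\eta'_s)|$ as $Y\to\infty$.

In the same limit, the conditioning does not affect the laws on $[1,Y_0]$. By Proposition~\ref{prop:poly}, the probability of disagreement there tends to zero as $Y\to\infty$ and then $s\to\infty$. Hence (F3), \eqref{e:poly} and \eqref{e:dec} give $\Lambda(x)\le C\sum_{b>Y_0}b^{-1-c_0/2}$. Let $Y_0\to\infty$.

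\emph{Step 3: conclusion.} Choose $n_0$ so that $\max_{z\in W}\|\partial_zv_0\|\le\frac12$ on $\mathcal V_{n_0}$. Let $R\ge n_0$, $\Lip(f)\le1$, $v_s=P^\omega_{s,t}f$, and $\mathsf L=\sup_s\Lip(v_s)$. Using the same stirring and rings in two copies shows that $\Lip(v_s)\le1+r\Gamma(t-s)$. Following a label until it enters $W$ then gives $\mathsf L\le\max(1+r\Gamma n_0,\mathsf L/2)$. So $v/(1+r\Gamma n_0)\in\mathcal V_n$ whenever $t,R\ge n\ge n_0$, and Step 2 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H}]
Let $g$ depend on $[1,r_1]$, with $r_1\ge r$, and put $a(t)=\max_{x\le r_1}\|\partial_xP_tg\|$. For $x>r_1$, let $\tau_x$ be the hitting time of $r_1$ by the label from $x$. By (F1),
\begin{equation}\label{e:hit}
\|\partial_xP_tg\|\le\E\big(a(t-\tau_x);\tau_x\le t\big).
\end{equation}
The density of $\tau_x$ at $s$ is at most $Cxs^{-3/2}$, and its sum over $x$ is at most $C(1+s)^{-1/2}$.

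Apply Proposition~\ref{prop:con} with $\delta=\frac1{20}$ to $f=P_tg$. Let $R'$ be the first bond beyond $R\vee r_1$ with no exchange before $t_0$. Given $\omega$, the sites beyond $R'$ evolve deterministically, so only $\partial_xf$ with $x\le R'$ matter. Since $\E R'<\infty$,
\[
a(t+t_0)\le\tfrac1{20}\sup_{t/2\le s\le t}a(s)+Ct^{-3/2}\int_0^ta.
\]
By induction, $a(t)\le C(1+t)^{-3/2}(1+\int_0^ta)$. Gr\"onwall's lemma then gives
\begin{equation}\label{e:32}
a(t)\le C(1+t)^{-3/2}.
\end{equation}
Summing \eqref{e:hit} over $x$ bounds the oscillation of $P_tg$ by $C(1+t)^{-1/2}$.
\end{proof}

\subsection{The corrector}
From now on $\alpha=1.99$.

\begin{proposition}\label{prop:cor}
Let $m$ be a sufficiently large integer. For small $\lambda>0$ there are a number $\fw\ge1$ and a continuous function $U$, vanishing at the empty configuration, such that
\begin{gather}
LU=\eta(m+1)-\varrho-\fw\,\big(\eta(m+1)-\eta(m)\big)+O(\lambda),\label{e:LU}\\
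\|\partial_yU\|\le C\min(y^{1-\alpha},e^{-\lambda y}),\quad\|\nabla_bU\|\le Cb^{-\alpha},\quad\|\partial_x\partial_yU\|\le C(x+y)^{-\alpha}.\label{e:Ub}
\end{gather}
As $\lambda\to0$, the number $\fw$ converges, and each $\partial_yU$ converges uniformly.
\end{proposition}

\begin{proof}
Let $\vartheta=\cosh\lambda-1$ and $u=\int_0^\infty e^{-\vartheta t}P_t(\eta(r)-\varrho)\,dt$. By Theorem~\ref{thm:H},
\[
Lu=-(\eta(r)-\varrho)+O(\lambda).
\]
By \eqref{e:hit} and \eqref{e:32}, $\|\partial_yu\|\le Ce^{-\lambda y}$, and each $\partial_yu$ converges uniformly as $\lambda\to0$.

\emph{Mixed differences.} The function $\mathsf b(x,y)=\|\partial_x\partial_yu\|$ is bounded. By (F1), it is subharmonic for the motion of two labels as long as both are outside $W$. The barrier $\Psi$ is superharmonic for this motion when $|z|$ is large. Indeed, the generator differs from that of independent walks only at points $(x,x+1)$ and $(x+1,x)$, where it has the extra term
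\[
-\tfrac12\big(\Psi(x,x)+\Psi(x+1,x+1)-2\Psi(x,x+1)\big)\le0.
\]

Now let $x\in W$ and let $y$ be large. Write $u=\int_0^{t_0}e^{-\vartheta t}P_t(\eta(r)-\varrho)\,dt+e^{-\vartheta t_0}P_{t_0}u$. Except with probability $Ce^{-cy}$, the label from $y$ stays beyond $y/2>R$ until time $t_0$. Its path is then determined by $\omega$. So Proposition~\ref{prop:con} gives
\[
\mathsf b(x,y)\le\delta\sup_{x',\,y'\ge y/2}\mathsf b(x',y')+C_\delta e^{-cy}.
\]
Let $\mathsf B=\sup\mathsf b/(\Psi+\epsilon')$ with $\epsilon'>0$. If $\delta$ is small, we obtain $\mathsf b\le(\mathsf B/2+C)(\Psi+\epsilon')$ whenever a coordinate lies in $W$ or $|z|$ is bounded. By optional stopping this holds everywhere, so $\mathsf B\le2C$. Letting $\epsilon'\to0$ gives $\mathsf b(x,y)\le C(x+y)^{-\alpha}$. In particular, $\partial_yu$ has oscillation at most $Cy^{1-\alpha}$.

\emph{The linear part.} For $y>x\ge r$, let $\tau$ be the hitting time of $x$ by the label from $y$. Then $\partial_yu(\eta)=\E\big(e^{-\vartheta\tau}\partial_xu(\eta_\tau)\big)$ and $\E e^{-\vartheta\tau}=e^{-\lambda(y-x)}$. So the convex hulls of the ranges of $e^{\lambda y}\partial_yu$ decrease in $y$. Let $c_\lambda$ be a point common to all of them. Then
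\[
\|\partial_yu-c_\lambda e^{-\lambda y}\|\le C\min(y^{1-\alpha},e^{-\lambda y}),
\]
and it follows that $c_\lambda$ converges as $\lambda\to0$.

Put $a_y=-2(y-r)$ for $r<y\le m$, and $a_y=c_\lambda e^{-\lambda y}$ for $y>m$. Define
\[
U=-u+\sum_{y>r}a_y\eta(y)+\text{const},\qquad\fw=1+\tfrac12(a_{m+1}-a_m).
\]
Then $\fw\ge1$ for large $m$, and summation by parts gives \eqref{e:LU}. The first and third bounds in \eqref{e:Ub} have been proved. The function $(L-\vartheta)U$ depends only on the first $m+1$ sites, so the second bound follows from the first and (F2).
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

We return to Definition~\ref{def:asep}, with $\varrho(\kappa^\pm)=\frac12$.

\subsection{The G\"artner transform at the boundary}
For $r'\le x\le N-r'$, the height $h(x)$ changes only through jumps across bond $x$. So G\"artner's identity \cite{Ga}, \cite[Lemma 3.1]{CS} holds:
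\begin{equation}\label{e:gart}
dZ_t(x)=\tfrac12\Delta Z_t(x)\,dt+dM_t(x).
\end{equation}
The martingales $M(x)$ have no common jumps. Their jumps are at most $C\eps Z(x)$ and occur at bounded rate. Fix $m>r'$ large enough for Proposition~\ref{prop:cor} to apply to both reservoirs. The next lemma replaces everything to the left of $m$ by a Robin condition.

\begin{lemma}\label{lem:bdry}
There are $A\in\mathbb R$, a convergent sequence $\fw=\fw_N\ge1$, and functions $F=F_N(\eta)$ such that the drift of $Z_t(m)F(\eta_t)$ equals
\[
\tfrac12\big(Z_t(m+1)-Z_t(m)\big)-\frac{A+o(1)}{2N}Z_t(m),
\]
uniformly in the configuration. For large $N$, $\|F-\fw\|\le N^{-1/3}$, and the sum over all possible moves of the squared change in $F$ is at most $N^{-3/4}$.
\end{lemma}

\begin{proof}
Let $j=\eta(m+1)-\eta(m)$. Let $\tilde L$ be the generator of the chain with the two jump rates across bond $m$ interchanged, and let $\tilde P_t$ be its semigroup. By \eqref{e:gart}, the drift of $Z(m)F$, divided by $Z(m)$, is
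\[
\mathcal LF=\big(j\sinh\eps+\cosh\eps-1\big)F+\tilde LF.
\]
We must arrange that
\begin{equation}\label{e:target}
\mathcal LF=\eps\big(\eta(m+1)-\tfrac12\big)+\eps^2\big(\tfrac14-\tfrac A2\big)+o(\eps^2).
\end{equation}
Take $U$ and $\fw$ from Proposition~\ref{prop:cor}, with $\kappa=\kappa^-$ and $\lambda=N^{-3/4}$. We evaluate $U$ with the sites beyond $N/2$ emptied, which causes errors smaller than any power of $N$. By \eqref{e:Ub}, $\|U\|\le CN^{0.01}$ and
\[
\tilde LU=LU+\eps\dot LU+o(\eps),
\]
where $\dot L$ is the coefficient of $\eps$ in the rates of $\tilde L$. Let $t_1=N^{1/10}$, and define
\[
V=\tfrac12\fw+jU+\dot LU,\qquad U_2=\int_0^{t_1}\Big(1-\frac s{t_1}\Big)\tilde P_sV\,ds,\qquad F=\fw+\eps U+\eps^2U_2.
\]
Since $\|U_2\|\le CN^{0.11}$, the bounds on $F$ hold. Write $\mathsf C_s=s^{-1}\int_0^s\tilde P_u\,du$. Then $\tilde LU_2=\mathsf C_{t_1}V-V$, and \eqref{e:LU} gives
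\[
\mathcal LF=\eps\big(\eta(m+1)-\tfrac12\big)+\eps^2\,\mathsf C_{t_1}V+o(\eps^2).
\]
It remains to show that $\mathsf C_{t_1}V$ converges uniformly to a constant.

Let $g$ be local and $1\le s\le t_1$. By \eqref{e:hit} and \eqref{e:32}, the function $u=\int_0^\infty e^{-t/s}P_t(g-\mu(g))\,dt$ satisfies $\|u\|\le\sum_x\|\partial_xu\|\le C\sqrt s$, and $\|\partial_xu\|$ decays exponentially on the scale $\sqrt s$. So $\tilde Lu=\mu(g)-g+O(s^{-1/2}+\eps\sqrt s)$, and
\begin{equation}\label{e:ces}
\|\mathsf C_sg-\mu(g)\|\le C_gs^{-1/2}.
\end{equation}
By \eqref{e:Ub}, $\dot LU$ converges uniformly to a continuous function. So $\mathsf C_{t_1}\dot LU$ converges uniformly to a constant.

For the term $jU$, let $U^{k}$ be $U$ evaluated with the sites beyond $k$ emptied. For fixed $k$, $\mathsf C_{t_1}(jU^k)$ converges to a constant by \eqref{e:ces}. For $k\le N$ a power of $2$, let $G_k=U^{2k}-U^k$. By \eqref{e:Ub}, $\|G_k\|\le Ck^{0.01}$, and the sum over all moves of the largest change in $G_k$ is at most
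\[
C\sum_b\min(b^{-\alpha},k^{1-\alpha})\le Ck^{-1/3}.
\]
Divide $[0,t_1]$ into equal intervals of length $s$ comparable to $k^{1/10}$, and freeze $G_k$ on each. Since $\mu(j)=0$, \eqref{e:ces} gives
\[
\|\mathsf C_{t_1}(jG_k)\|\le Ck^{0.01}s^{-1/2}+Csk^{-1/3}\le Ck^{-0.04}.
\]
This is summable over powers of $2$. So \eqref{e:target} holds with
\begin{equation}\label{e:A}
A=\mathsf A(\kappa^-,\dot\kappa^-)=\tfrac12-\lim_{i\to\infty}\lim_{\lambda\to0}\Big(\fw+2\mu(jU^{2^i})+2\mu(\dot LU)\Big).\qedhere
\end{equation}
\end{proof}

The map $\eta(x)\mapsto1-\eta(N+1-x)$ preserves the bulk dynamics and reflects the height function. So the lemma also holds at $N-m$, with $B=\mathsf A(\kappa^+,\dot\kappa^+)$.

\begin{remark}
The parameter $\mathsf A$ is an affine function of $\dot\kappa$. As a check, take $r=r'=1$, with creation and annihilation rates $\frac14\pm(\frac38+\frac a4)\eps$. Then \eqref{e:LU} holds exactly with $m=1$, $\fw=2$ and $U=-2\eta(1)$, and $\mu$ is Bernoulli. One finds $\mu(jU)=\frac12$ and $\mu(\dot LU)=-\frac54-\frac a2$. So $A=a$, in agreement with \cite{CS}.
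\end{remark}

\subsection{Tightness and identification of the limit}
Work on $\{m,\dots,N-m\}$. Let $\mathcal H=\frac12\Delta$ in the interior, let $\mathcal Hf(m)=(f(m+1)-f(m))/(2\fw)$, and define it likewise at the right end. This generator is symmetric for the weights $\fw_x$, which equal the respective $\fw$ at the ends and $1$ inside. Let $\bp_t=e^{t\mathcal H}$. For $t\le\bar TN^2$, the Nash inequality and the reflection coupling give
\begin{equation}\label{e:hk}
\bp_t(x,y)\le C(1+t)^{-1/2},\qquad\sum_y|\bp_t(x,y)-\bp_t(x',y)|\le C|x-x'|\,t^{-1/2}.
\end{equation}
By the spectral theorem, $\partial_t\bp_t(\cdot,y)$ has supremum norm at most $C(1+t)^{-3/2}$ and $\ell^2$ norm at most $C(1+t)^{-5/4}$.

Let $\mathsf e=Z\,(F/\fw-1)$ at the two ends and $\mathsf e=0$ inside, and let $M^{\mathsf e}$ be its martingale part. By \eqref{e:gart} and Lemma~\ref{lem:bdry},
\begin{equation}\label{e:sde}
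d(Z+\mathsf e)=\mathcal HZ\,dt-N^{-1}\mathsf vZ\,dt+dM+dM^{\mathsf e}.
\end{equation}
Here $\mathsf v$ vanishes inside, and $2\fw_x\mathsf v(x)$ equals $A+o(1)$ and $B+o(1)$ at the two ends. Hence
\begin{gather}
Z_t=\bp_tZ_0-\frac1N\int_0^t\bp_{t-s}(\mathsf vZ_s)\,ds+\int_0^t\bp_{t-s}\,dM_s+\mathcal R_t,\label{e:mild}\\
\mathcal R_t=\bp_t\mathsf e_0-\mathsf e_t-\int_0^t(\partial_t\bp)_{t-s}\,\mathsf e_s\,ds+\int_0^t\bp_{t-s}\,dM^{\mathsf e}_s.\notag
\end{gather}
Write $\|\cdot\|_n$ for the $L^n$ norm, with $n$ even. Burkholder's inequality gives, as in \cite[Lemma 4.18]{CS},
\begin{equation}\label{e:bdg}
\Big\|\int\sum_yf_s(y)\,dM_s(y)\Big\|_n^2\le\frac CN\int\sum_y\sup_{|s'-s|\le1}f_{s'}(y)^2\,\|Z_s(y)\|_n^2\,ds
\end{equation}
for deterministic $f$. The same bound holds for $M^{\mathsf e}$, with $N^{-3/4}$ in place of $N^{-1}$ and with the sum restricted to the two ends. Let $\mathsf m(T)=\sup_X\|\cZ^N_T(X)\|_n$. Then
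\begin{equation}\label{e:R}
\|\mathcal R_{N^2T}(x)\|_n\le CN^{-1/4}\sup_{S\le T}\mathsf m(S).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Skorokhod's representation theorem, we may assume that $\cZ_0^N$ is deterministic and converges uniformly. From \eqref{e:hk}--\eqref{e:R},
\[
\mathsf m(T)^2\le C+C\int_0^T(T-S)^{-1/2}\mathsf m(S)^2\,dS+CN^{-1/2}\sup_{S\le T}\mathsf m(S)^2.
\]
So $\mathsf m$ is bounded on $[0,\bar T]$, uniformly in $N$.

In macroscopic variables, the first term of \eqref{e:mild} is asymptotically equicontinuous. By \eqref{e:hk}--\eqref{e:R}, the increments of the other terms have $L^n$ norm at most
\[
C\big(|X-X'|^{1/2}+|T-T'|^{1/4}+N^{-1/4}\big).
\]
Here time increments of $\bp$ are reduced to space increments by the semigroup property. Apply Kolmogorov's criterion on the grid of integer microscopic times and sites. With probability tending to one, $Z$ changes by a factor at most $e^{C\eps\log N}$ between consecutive grid times. So $\cZ^N$ is tight, and its limit points are continuous.

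Let $\psi$ be smooth, with $\psi'(0)=A\psi(0)$ and $\psi'(1)=-B\psi(1)$. Sum \eqref{e:sde} against $N^{-1}\fw_x\psi(x/N)$ and use the symmetry of $\mathcal H$. In macroscopic time the left end contributes the drift $\frac12(\psi'(0)-A\psi(0)+o(1))Z(m)$, which vanishes in the limit. The same is true at the right end, and the terms $\mathsf e$ and $M^{\mathsf e}$ also vanish. So every limit point has the martingale property in Proposition~\ref{prop:known}(i).

To identify the bracket, apply It\^o's formula to $Z(x)^2$ in the interior. Since $(Z(x\pm1)-Z(x))^2=\eps^2Z(x)^2(1+O(\eps))$,
\[
d[M(x)]=\eps^2Z(x)^2(1+O(\eps))\,dt+d\big(Z(x)^2\big)-\tfrac12\Delta(Z^2)(x)\,dt-2Z_-(x)\,dM(x).
\]
Sum this against $N^{-2}\phi(x/N)$, for $\phi\in C_c^\infty(0,1)$, and integrate up to time $N^2T$. The last three terms are $O(1/N)$ in $L^1$. Therefore
\[
N^{-2}\sum_x\phi(x/N)\,[M(x)]_{N^2T}-\int_0^T\!\!\int_0^1\phi\,(\cZ^N_S)^2\,dX\,dS\longrightarrow0\quad\text{in }L^1.
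\]
As $\E[M(x)]_{N^2T}\le CN$, this extends to $\phi=\psi^2$ by approximation. Proposition~\ref{prop:known}(i) now identifies the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
We show that $\log\cZ^N_1-\log\cZ^N_1(0)$ is tight, uniformly over all initial configurations. Take any sequence of them, and shift the heights so that $\int\cZ^N_0=1$. Put $T_+=T\vee N^{-2}$, and define
\[
\mathsf n(T)^2=\int_0^1\|\cZ^N_T(X)\|_n^2\,dX,\qquad\Theta=\sup_{T\le T_1}\big(T_+^{1/2}\mathsf m(T)+T_+^{1/4}\mathsf n(T)\big).
\]
We bound the contribution of each term of \eqref{e:mild}, using \eqref{e:hk} and \eqref{e:bdg}.
\begin{itemize}
\item The first term contributes at most $C$ to $\Theta$.
\item The second contributes at most $C\int_0^T(T-S)^{-1/2}\mathsf m(S)\,dS$ to $\mathsf m(T)$, and at most $C\int_0^T(T-S)^{-1/4}\mathsf m(S)\,dS$ to $\mathsf n(T)$.
\item The third contributes at most $C\int_0^T(T-S)^{-1/2}\mathsf n(S)^2\,dS$ to $\mathsf n(T)^2$. To $\mathsf m(T)^2$ it contributes at most
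\[
\frac CT\int_0^{T/2}\mathsf n(S)^2\,dS+C\int_{T/2}^T(T-S)^{-1/2}\mathsf m(S)^2\,dS.
\]
\item The term $\mathcal R$ contributes at most $CN^{-1/4}\Theta$ to $\Theta$, by the bounds on $\partial_t\bp$ and $M^{\mathsf e}$.
\end{itemize}
Altogether $\Theta\le C+C(T_1^{1/4}+N^{-1/4})\Theta$. So $\Theta\le C$ for a small fixed $T_1$. The same bounds give
\[
\E\Big|\int\cZ_T^N-1\Big|\le CT^{1/4}+o(1)\qquad(T\le T_1).
\]
Here the weights $\fw_x$ are immaterial, because $\max\cZ_0^N\le C\sqrt N$.

Restart \eqref{e:mild} at a small positive time. The previous proof shows that $\cZ^N$ is tight on $[T,1]$ for every $T>0$, and that every limit point $\mathscr Z$ solves \eqref{e:SHE} there. Moreover $\PP(\mathscr Z_T\equiv0)\le CT^{1/4}$. Letting $T\to0$, Proposition~\ref{prop:known}(i) shows that $\mathscr Z_1$ is almost surely strictly positive. This proves the uniform tightness.

By stationarity, the rescaled height profiles in the steady state are therefore tight. By Theorem~\ref{thm:B}, every limit point is a stationary law for $\log\mathscr Z_T-\log\mathscr Z_T(0)$. By Proposition~\ref{prop:known}(ii), it equals $\Pi_{A,B}$.
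\end{proof}

\end{document}
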